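\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\out}{\operatorname{out}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Spectral gaps in smooth spaces]{The optimal exponent for comparing spectral gaps in smooth Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma(A,\|\cdot\|_X^2)$ be the reciprocal nonlinear spectral gap of a symmetric stochastic matrix $A\in M_n(\R)$ with respect to a Banach space $X$. Naor proved that $(1-\lambda_2(A))\gamma(A,\|\cdot\|_X^2)$ is $O(p^2)$ if $X=\ell_p$ and $p\ge 2$, and later that it is $O_X(\log n)$ whenever the $2$-smoothness constant $S$ of $X$ is finite. We prove an inequality that contains the first result and improves the second to $O(S^2(\log n)^{1-c/S^2})$. More precisely, the bound $(\log n)^{2\omega(X)/\pi+o(1)}$ holds, where $\omega(X)<\pi/2$ is the angle of sectoriality of symmetric Markov generators on $L_2(X)$. This exponent is optimal for every value of the angle: it is attained by $3$-regular expanders in a suitable $2$-smooth space. Equivalently, any $n$ points of $X$ embed into Hilbert space with quadratic average distortion $(\log n)^{\omega(X)/\pi+o(1)}$, and in general no smaller power suffices.
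\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A=(a_{ij})\in M_n(\R)$ be symmetric and stochastic, and assume throughout that its second largest eigenvalue satisfies $\lambda_2(A)<1$. For a real Banach space $X$, let $\gamma(A,\|\cdot\|_X^2)$ be the least $\gamma$ such that
\begin{equation}\label{eq:gamma}
\forall\, x_1,\ldots,x_n\in X,\quad \frac1{n^2}\sum_{i,j=1}^n\|x_i-x_j\|_X^2\le \frac{\gamma}{n}\sum_{i,j=1}^na_{ij}\|x_i-x_j\|_X^2 .
\end{equation}
For Hilbert space this constant is $1/(1-\lambda_2(A))$. The price of replacing Hilbert space by $X$ is therefore
$$
K_X(n)=\sup_{A}\,(1-\lambda_2(A))\,\gamma(A,\|\cdot\|_X^2),
$$
the supremum being over all such $A\in M_n(\R)$. We write $U\lesssim V$ if $U\le CV$ for a universal constant $C$, with subscripts listing any parameters on which $C$ may depend.

Naor proved in \cite[Thm.~1.5]{Nao14} that
\begin{equation}\label{eq:lp}
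\forall\, p\in[2,\infty),\qquad K_{\ell_p}(n)\lesssim p^2,
\end{equation}
and that the order $p^2$ is sharp. His proof uses two properties of $\ell_p$. The first is smoothness. Let $S_2(X)$ be the least $S\in[1,\infty]$ for which
\begin{equation}\label{eq:smooth}
\forall\, x,y\in X,\qquad \frac{\|x+y\|^2+\|x-y\|^2}{2}\le \|x\|^2+S^2\|y\|^2 ,
\end{equation}
and call $X$ \emph{$2$-smooth} if $S_2(X)<\infty$. One has $S_2(\ell_p)=\sqrt{p-1}$; see \cite{BCL94}. The second is that $\ell_p$ is $(2/p)$-Hilbertian. Here a space is called \emph{$\theta$-Hilbertian}, for $\theta\in(0,1]$, if it is a complex interpolation space $[W,H]_\theta$ with $H$ a Hilbert space (for $\theta=1$ this means $H$ itself). The general form of \eqref{eq:lp} in \cite[Cor.~4.7]{Nao14} is that such a space satisfies $K_X(n)\lesssim S_2(X)^2/\theta$.

Naor later dispensed with the second property at a logarithmic cost. If $X$ is $2$-smooth and $D$-isomorphic to a Hilbert space, then \cite[Thm.~12]{Nao21} gives
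\begin{equation}\label{eq:john}
K_X(n)\lesssim_{S_2(X)}\log(2D).
\end{equation}
John's theorem, applied to the span of $x_1,\ldots,x_n$, turns this into the bound $K_X(n)\lesssim_{S_2(X)}\log n$ for all $2$-smooth spaces. To our knowledge these are the best estimates available in this generality. It was suggested in \cite{Nao17}, after Theorem~11, that conceivably no logarithm is needed at all.

\begin{question}\label{Q:main}
How fast can $K_X(n)$ grow when $X$ is $2$-smooth?
\end{question}

Our first result shows that the first power of the logarithm is never the right answer.

\begin{theorem}\label{thm:universal}
There is a universal constant $c>0$ with the following property. Suppose that $S=S_2(X)<\infty$ and that $X$ is $D$-isomorphic to a real subspace of a $\theta$-Hilbertian space. Then every symmetric stochastic matrix $A$ satisfies
\begin{equation}\label{eq:universal}
\gamma(A,\|\cdot\|_X^2)\lesssim \frac{S^2}{\theta}\cdot\frac{(\log (2D))^{1-c/S^2}}{1-\lambda_2(A)} .
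\end{equation}
Consequently, every Banach space with $S=S_2(X)<\infty$ satisfies
\begin{equation}\label{eq:universal n}
\forall\, n\ge 2,\qquad K_X(n)\lesssim S^2(\log n)^{1-c/S^2}.
\end{equation}
\end{theorem}

The case $D=1$ of \eqref{eq:universal} contains \eqref{eq:lp}, and the case $\theta=1$ improves \eqref{eq:john} by a power of the logarithm.

\subsection{The optimal exponent}
Equip $X_\C=X+\ii X$ with the complex norm
$$
\|w\|^2=\frac1\pi\int_0^{2\pi}\|\Re(e^{\ii t}w)\|_X^2\,dt .
$$
For a Banach space $Y$, let $L_2^n(Y)$ be $Y^n$ with $\|y\|^2=\frac1n\sum_i\|y_i\|_Y^2$. A \emph{generator} is a matrix $L=t(I-P)$, where $t>0$ and $P$ is any symmetric stochastic matrix. Let $\omega(X)$ be the infimum of those $\sigma\in(0,\pi)$ for which there is $C<\infty$ such that, for all $n$ and all generators $L\in M_n(\R)$,
\begin{equation}\label{eq:sectorial}
\zeta\ne 0,\ |\arg\zeta|\ge\sigma\implies \|(L-\zeta)^{-1}\|_{L_2^n(X_\C)\to L_2^n(X_\C)}\le \frac{C}{|\zeta|}.
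\end{equation}

\begin{theorem}\label{thm:angle}
If $X$ is $2$-smooth then $\omega(X)<\pi/2$. Moreover, let $\e>0$ and let $E$ be a subspace of $X$ that is $D$-isomorphic to a real subspace of a $\theta$-Hilbertian space. Then every symmetric stochastic matrix $A$ satisfies
\begin{equation}\label{eq:angle}
\gamma(A,\|\cdot\|_E^2)\lesssim_{X,\e}\frac{(\log(2D))^{\frac{2\omega(X)}{\pi}+\e}}{\theta\,(1-\lambda_2(A))}.
\end{equation}
In particular, $K_X(n)\le(\log n)^{2\omega(X)/\pi+o(1)}$ as $n\to\infty$.
\end{theorem}

The next theorem shows that this exponent cannot be lowered, whatever the angle.

\begin{theorem}\label{thm:sharp}
Fix $\omega\in(0,\pi/2)$ and put $S=\tan(\frac\pi4+\frac\omega2)$. There is a separable Banach space $X$ with $S_2(X)\le S$ and $\omega(X)=\omega$ that has the following property. For every large even $n$, some $3$-regular graph on $n$ vertices has a normalized adjacency matrix $A_n$ with
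$$
\lambda_2(A_n)\le 0.99\qquad\text{and}\qquad \gamma(A_n,\|\cdot\|_X^2)=(\log n)^{\frac{2\omega}{\pi}+o(1)}.
$$
\end{theorem}

Since $n$ vectors span a space that is $\sqrt n$-isomorphic to a Hilbert space, the power of $\log(2D)$ in \eqref{eq:angle} is optimal as well. Note that
\begin{equation}\label{eq:S omega}
S^2=\frac{1+\sin\omega}{1-\sin\omega}.
\end{equation}
Thus for each $p>2$ there is a space with $S_2(X)\le S_2(\ell_p)$ in which the bounded quantity of \eqref{eq:lp} grows, along the even integers, like
$$
(\log n)^{\frac2\pi\arcsin\left(1-\frac2p\right)+o(1)}.
$$
This rules out the possibility that was raised in \cite{Nao17}. It also shows that no function of $\lambda_2(A)$ alone bounds $\gamma(A,\|\cdot\|_X^2)$ in such a space; compare \cite[Question~1.2]{Nao14}.

\subsection{Average distortion embeddings}
The duality theorem of \cite[Cor.~1.4]{Nao14} identifies $\sqrt{K_X(n)}$ with the infimum of those $\Delta$ such that for all $x_1,\ldots,x_n\in X$ one can find $y_1,\ldots,y_n\in\ell_2$ with
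\begin{equation}\label{eq:average}
\|y_i-y_j\|_2\le \Delta\|x_i-x_j\|_X\ \ \forall\, i,j,\qquad \sum_{i,j}\|y_i-y_j\|_2^2=\sum_{i,j}\|x_i-x_j\|_X^2 .
\end{equation}
Our theorems therefore have the following geometric form, which improves the bound $O_X(\sqrt{\log n})$ that comes from \cite{Nao21}.

\begin{corollary}
If $S=S_2(X)<\infty$, then \eqref{eq:average} can be achieved with
$$
\Delta\lesssim S(\log n)^{\frac12-\frac{c}{2S^2}},\qquad\text{and also with}\qquad \Delta\le(\log n)^{\frac{\omega(X)}{\pi}+o(1)}.
$$
For each $\omega\in(0,\pi/2)$, the latter exponent is best possible for some $2$-smooth space with $\omega(X)=\omega$.
\end{corollary}

One may also ask for the best exponent in terms of the smoothness constant alone. Let $\kappa(S)$ be the supremum of $\limsup_n\log K_X(n)/\log\log n$ over all $X$ with $S_2(X)\le S$. The theorems above and Lemma~\ref{lem:resolvent} below give, for universal $c,C>0$,
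\begin{equation}\label{eq:kappa}
\frac4\pi\arctan S-1\le\kappa(S)\le\min\Big\{C(S-1),\,1-\frac{c}{S^2}\Big\}.
\end{equation}
So $0<\kappa(S)<1$ for all $S>1$, the order of $\kappa(S)$ is $S-1$ as $S\to1$, and $\kappa(S)\to1$ as $S\to\infty$. We do not determine $\kappa(S)$ exactly. For large $S$, \eqref{eq:kappa} only places $1-\kappa(S)$ between multiples of $S^{-2}$ and $S^{-1}$.

\subsection{Related work and methods}
Two recent preprints treat neighboring questions. Polavarapu \cite{Pol26} bounds nonlinear spectral gaps of regular graphs with respect to Banach lattices in terms of cotype. The preprint \cite{SR26} concerns a superreflexive space whose sphere has no uniform embedding into Hilbert space, with expanders as the obstruction. Neither is used here; our subject is the rate of growth under $2$-smoothness.

The upper bounds keep the scheme of \cite{Nao14}: run the chain until it contracts $X$-valued mean-zero functions, and then return to one step by means of Markov type \cite{Bal92,NPSS06}. The new point is that analyticity forces this contraction to occur well before time $\log D$. Analyticity of Markov semigroups on uniformly convex spaces is due to Pisier \cite{Pis82}; see \cite{HL22} for quantitative versions. Harmonic measure in a sector was applied to the heat semigroup of the cube by Mendel and Naor \cite{MN14}, following an idea of Pisier.

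The lower bound starts from the Pytlik--Szwarc representations \cite{PS86}, which rest on the fact that moving the root of a tree reverses only a path. We replace their scalar parameter by a nilpotent matrix, and transplant the resulting norms to a random graph. The transplantation uses the long induced paths found in small subgraphs of random graphs, as in \cite{ABLT06}.

\section{Analyticity and Markov type}\label{sec:upper}

As a real space, $X_\C$ is a subspace of an $X$-valued $L_2$ space. Hence $S_2(X_\C)\le S_2(X)$, and a real matrix has the same norm on $L_2^n(X_\C)$ as on $L_2^n(X)$. If $L$ is a generator and $t>0$, then $e^{-tL}$ is symmetric and stochastic, so it is a contraction on every $L_2^n(Y)$. Integrating the derivative of $u\mapsto e^{-(t-u)\zeta}e^{-uL}g$ gives
\begin{equation}\label{eq:duhamel}
\Re\zeta\ge0\implies\|e^{-tL}g-e^{-t\zeta}g\|\le t\|(L-\zeta)g\|.
\end{equation}

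\begin{lemma}\label{lem:resolvent}
Suppose that $S=S_2(X)<\infty$.
\begin{enumerate}
\item[(a)] If $\zeta\neq0$ and $\Re\zeta\le|\Im\zeta|/(4\pi S^2)$, then $\|(L-\zeta)^{-1}\|\lesssim S^2/|\zeta|$ on $L_2^n(X_\C)$ for every generator $L$.
\item[(b)] If $0<\sigma<\omega(X)$, then there are generators $L_k$ and a number $\zeta$ with $|\zeta|=1$ and $\sigma\le|\arg\zeta|<\pi/2$ such that $\|(L_k-\zeta)^{-1}\|\to\infty$.
\item[(c)] $\omega(X)\lesssim S-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Generators are symmetric, so we may compute the resolvent norms on $L_2^n(Y)$, where $Y=(X_\C)^*$. Put $u=S^{-2}$. By \cite[Lem.~5]{BCL94}, the dual form of \eqref{eq:smooth} is
\begin{equation}\label{eq:convex}
\forall\, x,y\in Y,\qquad\|x\|^2+u\|y\|^2\le\frac{\|x+y\|^2+\|x-y\|^2}{2}.
\end{equation}
Thus $t\mapsto\|x+ty\|^2-ut^2\|y\|^2$ is convex. If $x^*$ is a subgradient of $\|\cdot\|^2$ at $x$, it follows that $\|x+y\|^2\ge\|x\|^2+x^*(y)+u\|y\|^2$. So every finitely valued random vector $W$ in $Y$ satisfies
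\begin{equation}\label{eq:variance}
\E W=0\implies \E\|x+W\|^2\ge\|x\|^2+u\,\E\|W\|^2 .
\end{equation}

Given a unit vector $g\in L_2^n(Y)$ and $P=e^{-tL}$, choose $(i,j)$ with probability $P_{ij}/n$ and set
$$
U=g_i,\qquad V=g_j,\qquad W=V-(Pg)_i .
$$
Norms of random vectors will be $L_2$ norms. The pair $(U,V)$ is exchangeable, and therefore
\begin{equation}\label{eq:exchange}
\|V+\ii U\|=\|U+\ii V\|=\|V-\ii U\|.
\end{equation}

(a) Take $\zeta=\pm\ii$ and $t=\pi/2$, and put $\delta=\|Pg\pm\ii g\|$. Applying \eqref{eq:variance} conditionally on $i$ gives $u\|W\|^2\le1-\|Pg\|^2\le2\delta$. By \eqref{eq:exchange},
$$
1=\|V\|\le\|V\pm\ii U\|\le\delta+S\sqrt{2\delta}.
$$
Hence $\delta\ge1/(4S^2)$. By \eqref{eq:duhamel} and rescaling of $L$, we get $\|(L-\ii\tau)g\|\ge|\tau|/(2\pi S^2)$ for all real $\tau$. The triangle inequality now proves (a) when $|\Re\zeta|\le|\Im\zeta|/(4\pi S^2)$. For the remaining $\zeta$, use the bound $1/|\Re\zeta|$ that follows from $(L-\zeta)^{-1}=\int_0^\infty e^{t\zeta}e^{-tL}dt$.

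(b) After rescaling, the failure of \eqref{eq:sectorial} gives generators $L_k$, unit vectors $g_k$ and unimodular $\zeta_k$ with $|\arg\zeta_k|\ge\sigma$ and $\|(L_k-\zeta_k)g_k\|\to0$. Pass to a subsequence along which $\zeta_k\to\zeta$. Part (a) forces $\Re\zeta>0$.

(c) Take $\zeta,L_k,g_k$ as in the proof of (b), let $t=1$, and write $\mu=e^{-\zeta}$. By \eqref{eq:duhamel}, $\|V-\mu U-W\|\to0$. Put $q=|\mu|^2+u\|W\|^2$. Up to errors that tend to $0$ with $k$,
\begin{gather*}
1+q+2|\Im\mu|\le\|V+\ii U\|^2\le\frac4{1+u},\\
1+uq\le\|\mu U+W\|^2+u\|\mu U-W\|^2\le2|\mu|^2+2\|W\|^2\le\frac{2q}u .
\end{gather*}
In each line the first inequality comes from \eqref{eq:variance} and the second from \eqref{eq:convex}; the first line also uses \eqref{eq:exchange}. Eliminating $q$ gives
$$
2|\Im\mu|\le\frac4{1+u}-1-\frac{u}{2-u^2}\lesssim1-u\lesssim S-1.
$$
Finally, $|\Im\mu|=e^{-\Re\zeta}|\sin\Im\zeta|\gtrsim\sigma$.
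\end{proof}

Suppose that \eqref{eq:sectorial} holds and that $0<\alpha<\frac\pi2-\sigma$. Cauchy's formula on the boundary of $\{|\zeta|<1/|z|\}\cup\{|\arg\zeta|<\sigma\}$ yields the standard estimate
\begin{equation}\label{eq:semigroup}
|\arg z|\le\alpha\implies\|e^{-zL}\|_{L_2^n(X_\C)\to L_2^n(X_\C)}\le K
\end{equation}
for all generators $L$, with $1\le K\lesssim C/\cos(\sigma+\alpha)$.

\begin{proposition}\label{prop:three lines}
Suppose that $X$ is $2$-smooth, satisfies \eqref{eq:semigroup} for some $\alpha\in(0,\pi/2)$, and is $D$-isomorphic to a real subspace of a $\theta$-Hilbertian space. With $\beta=2\alpha/\pi$, every symmetric stochastic $A$ satisfies
$$
\gamma(A,\|\cdot\|_X^2)\lesssim\frac{S_2(X)^2}{\theta}\cdot\frac{(\log(2D))^{1-\beta}(\log(2K))^{\beta}}{1-\lambda_2(A)}.
$$
\end{proposition}

\begin{proof}
Let $L=(I-A)/(1-\lambda_2(A))$, and let $\Pi$ be the averaging projection. The matrix $e^{-tL}(I-\Pi)$ has norm at most $e^{-t}$ on Hilbert-valued $L_2^n$, and at most $2$ on any $L_2^n(W)$. By interpolation, its norm on $L_2^n(X)$, and so on $L_2^n(X_\C)$, is at most $2De^{-\theta t}$.

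Let $F(z)$ be the restriction of $e^{-zL}$ to the mean-zero subspace of $L_2^n(X_\C)$, and put $t_1=2\theta^{-1}\log(2D)$. Then $\|F(t)\|\le1/(2D)$ for $t\ge t_1$. We claim that there is $t_0>0$ with
\begin{equation}\label{eq:t0}
\|F(t_0)\|\le\tfrac12,\qquad t_0\lesssim\theta^{-1}(\log(2D))^{1-\beta}(\log(2K))^\beta .
\end{equation}
If $D\le K$, take $t_0=t_1$. Otherwise consider
$$
w\longmapsto F\big(t_1(\sin(\pi w/2))^\beta\big),\qquad0\le\Re w\le1 .
$$
The sine maps the open strip into the open right half-plane, and the line $\Re w=1$ into $[1,\infty)$. So this function is continuous on the strip, holomorphic inside it, bounded by $K$ everywhere, and bounded by $1/(2D)$ on $\Re w=1$. By the three lines theorem, its norm at $w=\log(2K)/\log(2D)$ is at most $K(2D)^{-w}=\frac12$. This proves \eqref{eq:t0}.

Now take $x=(x_1,\ldots,x_n)\in L_2^n(X)$, which we may assume has mean zero. By \eqref{eq:t0} and convexity,
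$$
\frac1{n^2}\sum_{i,j}\|x_i-x_j\|^2\le4\|x\|^2\le16\|x-e^{-t_0L}x\|^2\le\frac{16}n\sum_{i,j}(e^{-t_0L})_{ij}\|x_i-x_j\|^2 .
$$
The matrix $e^{-t_0L}$ is the expectation of $A^k$ when $k$ is Poisson with mean $t_0/(1-\lambda_2(A))$. The Markov type theorem of \cite{NPSS06}, with the constant recorded in \cite[Thm.~4.3]{Nao14}, states that
$$
\sum_{i,j}(A^k)_{ij}\|x_i-x_j\|^2\lesssim S_2(X)^2\,k\sum_{i,j}a_{ij}\|x_i-x_j\|^2 .
$$
Taking the expectation over $k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:universal} and~\ref{thm:angle}]
Define $\alpha\in(0,\pi/4)$ by $\tan(2\alpha)=1/(4\pi S^2)$. Lemma~\ref{lem:resolvent}(a) gives \eqref{eq:sectorial} with $\sigma=\frac\pi2-2\alpha$ and $C\lesssim S^2$. Hence $\omega(X)<\pi/2$, and \eqref{eq:semigroup} holds with $K\lesssim S^4$. As $\beta$ has order $S^{-2}$, we have $(\log(2K))^\beta\lesssim1$, and Proposition~\ref{prop:three lines} gives \eqref{eq:universal}.

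For \eqref{eq:angle}, apply the proposition to $E$ with $\alpha$ slightly below $\frac\pi2-\omega(X)$; then $K$ depends only on $X$ and $\e$. The bounds on $K_X(n)$ follow by applying \eqref{eq:universal} and \eqref{eq:angle} to the span of $x_1,\ldots,x_n$, with $\theta=1$ and $D=\sqrt n$.
\end{proof}

\section{Fractional orientations of sparse graphs}\label{sec:graphs}

The remainder of the paper proves Theorem~\ref{thm:sharp}. Fix $\omega$ and $S$ as in its statement. From now on, implicit constants may depend on $\omega$, and $n$ is an even integer that is large in terms of $\omega$. The main step is the following finite-dimensional statement.

\begin{proposition}\label{prop:finite}
There are a $3$-regular $n$-vertex graph, whose normalized adjacency matrix satisfies $\lambda_2(A_n)\le0.99$, and a finite-dimensional normed space $X_n$, such that:
\begin{enumerate}
\item[(i)] $S_2(X_n)\le S$;
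\item[(ii)] every subspace of $X_n$ of dimension at most $\log n$ is $S$-isomorphic to a Hilbert space;
\item[(iii)] $\gamma(A_n,\|\cdot\|_{X_n}^2)\ge(\log n)^{2\omega/\pi-o(1)}$.
\end{enumerate}
\end{proposition}

This section contains the combinatorial part of the proof, and Section~\ref{sec:norm} the analytic part. Both use the parameters
\begin{equation}\label{eq:parameters}
\ell=\log\log n,\qquad m=\Big\lfloor\frac{\log n}{\ell^6}\Big\rfloor,\qquad r=\lceil m\ell\rceil,\qquad p=2+\frac1{\ell^2}.
\end{equation}

\begin{lemma}\label{lem:graph}
There is a $3$-regular graph on $V=\{1,\ldots,n\}$ with $\lambda_2(A_n)\le0.99$ from which one can delete at most $\sqrt n$ edges so that the remaining graph $G$ has girth greater than $100r$ and satisfies
\begin{equation}\label{eq:sparse}
|U|\le\sqrt n\implies e(U)\le\Big(1+\frac1{100r}\Big)|U| .
\end{equation}
Here $e(U)$ is the number of edges of the induced subgraph $G[U]$.
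\end{lemma}

\begin{proof}
Put $g=100r=o(\log n)$. Pair $3n$ half-edges, three at each vertex, uniformly at random. Any $j\le n$ prescribed disjoint pairs occur with probability at most $n^{-j}$. For $k\le\sqrt n$ and $j=\lfloor(1+1/g)k\rfloor+1$, the expected number of $k$-sets that span at least $j$ edges is thus at most
$$
\Big(\frac{en}k\Big)^k8^k\Big(\frac{3k}n\Big)^j\le\Big(24e\,(3/\sqrt n)^{1/g}\Big)^k .
$$
The sum over $k$ is $o(1)$. The expected number of cycles of length at most $g$ is at most $\sum_{j\le g}6^j=n^{o(1)}$. The pairing gives a simple graph with probability bounded away from $0$ \cite{Bol80}, and conditionally on this, $\lambda_2\le\frac{2\sqrt2}3+o(1)$ with probability $1-o(1)$ \cite{Fri08}. Choose a simple outcome with this eigenvalue bound, with \eqref{eq:sparse}, and with at most $\sqrt n$ short cycles. Delete an edge from each short cycle.
\end{proof}

Paths, distances $d(\cdot,\cdot)$ and balls $B(\cdot,\cdot)$ refer to $G$, and $B_T(\cdot,\cdot)$ denotes a ball in the path metric of $G[T]$. Call $T\subseteq V$ \emph{convex} if it contains every path of length at most $30r$ whose endpoints are in $T$. Intersections of convex sets are convex. By the girth bound, a ball of radius at most $m+2$ is convex and induces a tree.

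\begin{lemma}\label{lem:hull}
Every $U\subseteq V$ with $|U|\le2n^{1/3}$ lies in a convex set of size at most $90r|U|$.
\end{lemma}

\begin{proof}
Assume that $U\neq\emptyset$, and start from $U$. If the current set is not convex, some path of length between $2$ and $30r$ meets it exactly at its endpoints. Adjoin this path. Each step adds fewer than $30r$ vertices, and raises the number of edges minus the number of vertices by at least $1$. After $2|U|$ steps this difference would be at least $|U|$, for a set of size at most $90r|U|\le\sqrt n$. This contradicts \eqref{eq:sparse}, so the process stops earlier.
\end{proof}

An \emph{orientation} of $T\subseteq V$ assigns numbers $o(x,y)\ge0$ to ordered pairs of adjacent vertices of $T$, so that $o(x,y)+o(y,x)=1$. For $x\in T$ put
$$
\out_o(x)=\sum_yo(x,y),\quad\rho_o(x)=(1-\out_o(x))_+,\quad\delta_o(x)=(\out_o(x)-1)_+ .
$$
A tree directed towards a root has $\delta_o=0$, and $\rho_o$ is the indicator of the root. Call $o$ \emph{admissible} if
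\begin{equation}\label{eq:admissible}
\forall\, y\in T,\qquad\sum_{x\in B_T(y,m)}\delta_o(x)\le\frac3\ell .
\end{equation}
Admissibility passes to restrictions to subsets of $T$, and it implies $\out_o\le2$.

\begin{lemma}\label{lem:extension}
Let $T\subseteq T'$, where $T$ is convex and $|T'|\le\sqrt n$. Every admissible orientation of $T$ extends to an admissible orientation $o'$ of $T'$ such that $o'(x,y)=0$ whenever $x\in T$ and $y\in T'\smallsetminus T$.
\end{lemma}

\begin{proof}
We use induction on $|T'\smallsetminus T|$, with degrees taken in $G[T']$. Suppose that some $v\in T'\smallsetminus T$ has degree at most $1$. Extend to $T'\smallsetminus\{v\}$, and direct the edge at $v$, if there is one, away from $v$. Then $\delta_{o'}(v)=0$, while the old out-degrees and distances are unchanged. So \eqref{eq:admissible} persists.

Otherwise, let $U$ be a component of $G[T'\smallsetminus T]$. Let $k$ be the number of edges from $U$ to $T$, and let $j$ be the number of vertices of $U$ of degree $3$. We claim that $k\le|U|/(10r)$. If $k\le1$, then $G[U]$ contains a cycle, so $|U|>100r$. If $k\ge2$, then convexity and the girth bound show that the endpoints in $U$ of these $k$ edges have mutual distances at least $30r-1$ in $G[U]$. The balls of radius $10r$ around them in $G[U]$ are disjoint, and each has more than $10r$ vertices. This proves the claim. Summing degrees and using \eqref{eq:sparse},
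$$
j=2e(U)+k-2|U|\le\frac{0.12\,|U|}r .
$$
If $j=k=0$, then $G[U]$ is a cycle of length greater than $100r$. If not, the $|U|-j\ge0.88|U|$ vertices of degree $2$ in $U$ form at most $(3j+k)/2\le0.23|U|/r$ paths. In both cases $G[T']$ has a path $v_0,\ldots,v_{3r+1}$ whose interior vertices lie in $U$ and have degree $2$.

Extend the orientation to $T''=T'\smallsetminus\{v_1,\ldots,v_{3r}\}$ by induction, and put
$$
o'(v_i,v_{i+1})=\min\{1,(i/r-1)_+\},\qquad0\le i\le3r .
$$
Out-degrees in $T''$ do not change. We have $\delta_{o'}(v_i)=1/r$ for $r<i\le2r$, and $\delta_{o'}=0$ at the other new vertices. Since $r>2m$, a ball $B_{T'}(y,m)$ that contains some $v_i$ with $r<i\le2r$ consists of new vertices. Its sum in \eqref{eq:admissible} is then at most $(2m+1)/r\le3/\ell$. Any other such ball meets $T''$ in a subset of $B_{T''}(y',m)$ for some $y'\in\{y,v_0,v_{3r+1}\}$, so it satisfies \eqref{eq:admissible} too.
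\end{proof}

\section{Construction of the norm}\label{sec:norm}

Each admissible orientation will define an $\ell_p$-type seminorm on functions $V\to\R^m$, and any two of these will be comparable. We then minimize over orientations of small sets, with a penalty for the uncovered vertices, and take the convex envelope. Both operations preserve upper bounds on second differences, which is why the resulting norm is smooth.

\subsection{A nilpotent matrix}
Write $|\cdot|$ for the Euclidean norm on $\C^m$, and set
$$
\omega_0=\omega-\ell^{-1/2},\qquad\nu=\frac{2\omega_0}\pi,\qquad s_0=\tan\Big(\frac\pi4+\frac{\omega_0}2\Big).
$$
The derivative of $\log\tan(\frac\pi4+\frac t2)$ is $1/\cos t\ge1$, so $s_0\le Se^{-1/\sqrt\ell}$. Thus for large $n$,
\begin{equation}\label{eq:slack}
(1+O(1/\ell))\,s_0\le S .
\end{equation}

\begin{lemma}\label{lem:Z}
There are $Z\in M_m(\R)$ with $\|Z\|\le1$ and $Z^m=0$, and a unit vector $\xi\in\R^m$, such that
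\begin{gather}
\forall\, v\in\C^m,\ \forall\, t\in\R,\qquad|v-e^{\ii t}Zv|\le s_0|v-e^{-\ii t}Zv|,\label{eq:symbol}\\
|\xi-Z\xi|\lesssim m^{-\nu},\qquad\sum_{j\ge0}|Z^j(\xi-Z\xi)|^2\lesssim1.\label{eq:xi}
\end{gather}
\end{lemma}

\begin{proof}
Identify $\C^m$ with the polynomials of degree less than $m$ in the Hardy space $H^2$ of the disc. A bounded holomorphic function acts on $\C^m$ by multiplication followed by truncation, and this is a contractive algebra homomorphism. Let $B$ and $Z$ correspond to
$$
b(w)=(1-w)^\nu\qquad\text{and}\qquad z(w)=\frac{1-b(w)}{1+b(w)} .
$$
We have $|\arg b|\le\omega_0$, $|b|\le2$, $|z|\le1$ and $z(0)=0$, and the Taylor coefficients are real. So $Z$ is a real contraction with $Z^m=0$.

Integrals below are with respect to normalized measure on the circle. The number $\langle Bu,u\rangle=\int b|u|^2$ lies in the sector $|\arg|\le\omega_0$, so $|\Im\langle Bu,u\rangle|\le|Bu||u|\sin\omega_0$. Write $v=(I+B)u$, so that $Zv=(I-B)u$. Then
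$$
|v-e^{\pm\ii t}Zv|^2=4\,|\cos(t/2)Bu\mp\ii\sin(t/2)u|^2 .
$$
This lies between $1-\sin\omega_0$ and $1+\sin\omega_0$ times $4\cos^2(t/2)|Bu|^2+4\sin^2(t/2)|u|^2$. By \eqref{eq:S omega} for $\omega_0$, we obtain \eqref{eq:symbol}.

Let the coefficients of $\xi$ be proportional to $\sin(\pi(j+1)/(m+1))$ for $0\le j<m$. Then $\int|1-w|^2|\xi|^2=2-2\cos\frac\pi{m+1}\le\pi^2/m^2$. Since $|1-z|\le2|b|$, Jensen's inequality gives
$$
|\xi-Z\xi|^2\le4\int|1-w|^{2\nu}|\xi|^2\lesssim m^{-2\nu}.
$$
Finally, the sum in \eqref{eq:xi} is at most
\[
\int\frac{|1-z|^2}{1-|z|^2}|\xi|^2=\int\frac{|b|^2}{\Re b}|\xi|^2\le\frac2{\cos\omega}.\qedhere
\]
\end{proof}

Put $s_1=s_0(2m)^{1-2/p}=(1+O(1/\ell))s_0$, and for $v\in\R^m$ define
$$
Q(v)=\sum_{j\ge0}|Z^j(I-Z^2)v|^p\le8m|v|^p .
$$

\begin{lemma}\label{lem:line}
All $u_0,\ldots,u_k\in\R^m$ satisfy
\begin{equation}\label{eq:line}
Q(u_0)+\sum_{i<k}|u_{i+1}-Zu_i|^p\le s_1^p\Big(\sum_{i<k}|u_i-Zu_{i+1}|^p+Q(u_k)\Big).
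\end{equation}
If $u_0=u_k$, then \eqref{eq:line} also holds with both $Q$ terms removed. If $k=m$, then
\begin{equation}\label{eq:long}
Q(u_0)\le s_1^p\sum_{i<m}|u_i-Zu_{i+1}|^p .
\end{equation}
\end{lemma}

\begin{proof}
A two-sided sequence $(u_i)$ is recovered from $c_i=u_i-Zu_{i+1}$ by $u_i=\sum_{j<m}Z^jc_{i+j}$. The convolution operator $(c_i)\mapsto(u_i-Zu_{i-1})$ thus has norm at most $2m$ on $\ell_\infty(\mathbb Z;\C^m)$. By Plancherel's theorem and \eqref{eq:symbol}, it has norm at most $s_0$ on $\ell_2(\mathbb Z;\C^m)$. By interpolation, its norm on $\ell_p(\mathbb Z;\C^m)$ is at most $s_1$.

Applying this to the extension $u_{-j}=Z^ju_0$, $u_{k+j}=Z^ju_k$ ($j\ge1$) gives \eqref{eq:line}. If $u_0=u_k$, repeat the sequence $j$ times, divide by $j$, and let $j\to\infty$. For \eqref{eq:long}, apply \eqref{eq:line} to $u_i-Z^{m-i}u_m$. This sequence starts at $u_0$, ends at $0$, and has the same $c_0,\ldots,c_{m-1}$.
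\end{proof}

\subsection{Comparison of orientations}
Let $\Phi$ be the space of functions $\f:V\to\R^m$, and write $|\f|_2^2=\sum_x|\f(x)|^2$. For an orientation $o$ of $T$ put
$$
F_o(\f)=\sum_{x\in T}f_o(x),\qquad f_o(x)=\sum_yo(x,y)|\f(x)-Z\f(y)|^p+\rho_o(x)Q(\f(x)).
$$
Let $s_2=s_1(1+3s_1^p/\ell)^{1/p}=(1+O(1/\ell))s_0$.

\begin{lemma}\label{lem:comparison}
Any two admissible orientations $o,o'$ of the same set $T$ satisfy $F_{o'}\le s_2^pF_o$.
\end{lemma}

\begin{proof}
The function $o-o'$ is antisymmetric, so it is a flow, with divergence $h=\out_o-\out_{o'}$. By flow decomposition, $(o-o')_+$ is a nonnegative combination of directed cycles and directed paths, in which the paths starting at $x$ have total weight $h(x)_+$ and those ending at $x$ have total weight $(-h(x))_+$. We obtain $o$ by adding this combination to $\min\{o,o'\}$, and $o'$ by adding its reversal instead. Applying Lemma~\ref{lem:line} to the values of $\f$ along each path and cycle gives
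$$
F_{o'}(\f)\le s_1^p\sum_{x,y}o(x,y)|\f(x)-Z\f(y)|^p+\sum_xk(x)Q(\f(x)),
$$
where $k=\rho_{o'}-h_++s_1^p(-h)_+$. Where $h\ge0$, we have $k=\rho_{o'}-h\le\rho_o$. Where $h<0$, we have
$$
k\le s_1^p(\rho_{o'}-h)=s_1^p(1+\delta_{o'}-\out_o)\le s_1^p(\rho_o+\delta_{o'}).
$$
Hence
\begin{equation}\label{eq:with defect}
F_{o'}(\f)\le s_1^p\Big(F_o(\f)+\sum_{x\in T}\delta_{o'}(x)Q(\f(x))\Big).
\end{equation}

We next show that
\begin{equation}\label{eq:local Q}
\forall\, x\in T,\qquad Q(\f(x))\le s_1^p\sum_{y\in B_T(x,m)}f_o(y).
\end{equation}
Root the tree $B_T(x,m)$ at $x$, and run the following walk from $x$ for at most $m$ steps. At $y$, it moves to a child $y'$ with probability $o(y,y')/w(y)$, and stops with probability $\rho_o(y)/w(y)$, where $w(y)$ is the normalizing sum. Since $\rho_o+\out_o\ge1$, we have $w(x)\ge1$. For the same reason, a vertex $y$ of depth less than $m$ with parent $y^-$ has $w(y)\ge1-o(y,y^-)=o(y^-,y)$. By induction on depth, the walk traverses $(y,y')$ with probability at most $o(y,y')$, and stops at a vertex $y$ of depth less than $m$ with probability at most $\rho_o(y)$.

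Apply \eqref{eq:line} along the walk if it stops before making $m$ steps, and \eqref{eq:long} otherwise. Taking expectations proves \eqref{eq:local Q}. By \eqref{eq:local Q} and the admissibility of $o'$, the last sum in \eqref{eq:with defect} is at most $3s_1^pF_o(\f)/\ell$.
\end{proof}

\subsection{Minimizing over orientations}
Write $[\f]_x=\sum_{y\in B(x,1)}|\f(y)|^p$, so that $\sum_x[\f]_x\le4|\f|_2^p$. For a pair $c=(T,o)$ with $o$ admissible, define
\begin{gather*}
M_c(\f)^p=F_o(\f)+(2^{-m}|\f|_2)^p,\qquad R_T(\f)=32m\sum_{x\notin T}[\f]_x,\\
N_c(\f)^p=M_c(\f)^p+R_T(\f).
\end{gather*}
Both $M_c$ and $N_c$ are $\ell_p$ sums of finitely many Hilbertian seminorms.

Let $c'=(T',o')$ extend $c$ as in Lemma~\ref{lem:extension}. Then $f_{o'}=f_o$ on $T$, and $f_{o'}(x)\le(8+8m)[\f]_x$ for all $x\in T'$. So
\begin{equation}\label{eq:extend}
M_c\le M_{c'},\qquad N_{c'}(\f)^p\le N_c(\f)^p-16m\sum_{x\in T'\smallsetminus T}[\f]_x .
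\end{equation}
If instead $c_0$ is the restriction of $c$ to $T_0\subseteq T$, then $\rho_o(x)$ increases by at most the number of neighbors of $x$ in $T\smallsetminus T_0$. Since $Q(v)\le8m|v|^p$,
\begin{equation}\label{eq:restrict}
N_{c_0}(\f)^p\le N_c(\f)^p+40m\sum_{x\in T\smallsetminus T_0}[\f]_x .
\end{equation}

Call $c=(T,o)$ a \emph{chart} if $o$ is admissible, $T$ is convex (possibly empty), and $|T|\le n^{1/3}$. The charts form a compact set. Let
$$
M=\max_{c\text{ a chart}}M_c,\qquad N=\min_{c\text{ a chart}}N_c .
$$
Then $M$ is a norm, and $N$ is continuous and absolutely homogeneous. By Lemmas~\ref{lem:hull} and~\ref{lem:extension}, any two charts extend to a common set of size at most $\sqrt n$. Lemma~\ref{lem:comparison} and \eqref{eq:extend} then show that
\begin{equation}\label{eq:MN}
M\le s_2N .
\end{equation}

The next lemma says that the penalty $R_T$ is negligible at a minimizing chart. Set
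\begin{equation}\label{eq:tau}
\tau=4n^{-(p-2)/10}\le4e^{-m\ell^4/10}.
\end{equation}

\begin{lemma}\label{lem:cover}
If $E\subseteq\Phi$ is a subspace of dimension at most $\log n$, then there is a convex set $T_1$ with $|T_1|\le n^{1/3}$ and
\begin{equation}\label{eq:cover}
\forall\,\f\in E,\qquad\sum_{x\notin T_1}[\f]_x\le\tau|\f|_2^p .
\end{equation}
Moreover, if a chart $c=(T,o)$ satisfies $N_c(\f)=N(\f)$, then $R_T(\f)\le112m\tau|\f|_2^p$.
\end{lemma}

\begin{proof}
Let $(\f_i)$ be an orthonormal basis of $E$. At most $n^{1/5}\log n$ vertices $y$ satisfy $\sum_i|\f_i(y)|^2>n^{-1/5}$. By Lemma~\ref{lem:hull}, they and their neighbors lie in a convex set $T_1$ of size at most $n^{1/3}$. If $x\notin T_1$ and $y\in B(x,1)$, then $|\f(y)|\le n^{-1/10}|\f|_2$ for all $\f\in E$. This gives \eqref{eq:cover}.

For the second assertion take $E=\R\f$. Restrict $c$ to the convex set $T\cap T_1$, and then extend it to $T_1$. The result is a chart. By minimality, \eqref{eq:extend} and \eqref{eq:restrict},
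$$
16m\sum_{x\in T_1\smallsetminus T}[\f]_x\le40m\sum_{x\in T\smallsetminus T_1}[\f]_x\le40m\tau|\f|_2^p .
$$
Together with \eqref{eq:cover}, this yields $\sum_{x\notin T}[\f]_x\le\frac72\tau|\f|_2^p$.
\end{proof}

\begin{lemma}\label{lem:semiconcave}
There is $\Theta=1+O(1/\ell)$ such that all $\f,\psi\in\Phi$ satisfy
\begin{equation}\label{eq:semiconcave}
\frac{N(\f+\psi)^2+N(\f-\psi)^2}2\le N(\f)^2+\Theta M(\psi)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\f\ne0$, and let $c=(T,o)$ be a minimizing chart for $\f$. There are vectors $u_i,v_i$ in Euclidean spaces such that
$$
h(t):=N_c(\f+t\psi)^2=\Big(\sum_i|u_i+tv_i|^p\Big)^{2/p}.
$$
As $p>2$, this function is $C^2$ near $0$, and
$$
h''(0)\le2(p-1)N(\f)^{2-p}\sum_i|u_i|^{p-2}|v_i|^2 .
$$
Apply H\"older's inequality separately to the terms of $M_c$ and to those of $R_T$. Since $M_c(\f)\le N(\f)$, we get
$$
\frac{h''(0)}{2(p-1)}\le M(\psi)^2+\Big(\frac{R_T(\f)}{N(\f)^p}\Big)^{1-2/p}R_T(\psi)^{2/p}.
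$$
We have $|\f|_2\le2^mN(\f)$, $|\psi|_2\le2^mM(\psi)$ and $1-2/p\ge1/(3\ell^2)$. By Lemma~\ref{lem:cover} and \eqref{eq:tau}, the last term is at most
$$
(112m\tau8^m)^{1-2/p}\cdot128m4^mM(\psi)^2\le e^{-m\ell^2/30+O(m)}M(\psi)^2 .
$$
Thus $h''(0)\le2\Theta M(\psi)^2$, with $\Theta=1+O(1/\ell)$ independent of $\f$ and $\psi$.

Now let $\f,\psi$ be linearly independent, and put $g(t)=N(\f+t\psi)^2-\Theta t^2M(\psi)^2$. Apply the above at each point $\f+t\psi$. It shows that, at every $t$, the continuous function $g$ is touched from above by a function with nonpositive second derivative there. Such a $g$ is concave. Indeed, otherwise adding an affine function and a small negative multiple of $t^2$ to $g$ would create a local minimum, which is impossible. Concavity gives \eqref{eq:semiconcave}, and the case of dependent $\f,\psi$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
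Let $X_n$ be $\Phi$ equipped with
$$
\|\f\|^2=\inf\Big\{\sum_it_iN(\f_i)^2:\ \f=\sum_it_i\f_i\text{ is a convex combination}\Big\}.
$$
The right hand side is convex, even and $2$-homogeneous. Since $M^2$ is convex, \eqref{eq:MN} gives
\begin{equation}\label{eq:sandwich}
M/s_2\le\|\cdot\|\le N .
\end{equation}
In particular $\|\cdot\|$ is a norm.

\smallskip
(i) Apply \eqref{eq:semiconcave} to each pair $(\f_i,\psi)$, average with the weights $t_i$, and take the infimum. With \eqref{eq:sandwich} and \eqref{eq:slack}, this gives $S_2(X_n)\le\sqrt\Theta\,s_2\le S$.

\smallskip
(ii) Given such a subspace $E$, take $T_1$ from Lemma~\ref{lem:cover}. Extend the empty chart to a chart $c$ on $T_1$. For $\f\in E$,
$$
\|\f\|\le N_c(\f)\le(1+32m\tau8^m)^{1/p}M(\f)\le(1+O(1/\ell))s_2\|\f\| .
$$
The space $(E,N_c)$ is isometric to a subspace of $\ell_p(\ell_2)$, and hence of $L_p$. By Lewis's theorem \cite{Lew78}, its distance from Hilbert space is at most $(\dim E)^{1/2-1/p}=1+O(1/\ell)$. Now use \eqref{eq:slack}.

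\smallskip
(iii) Put $\eta=(I-Z^2)^{-1}\xi$, so that $|\eta|\le m$. For $y\in V$ define $\f_y\in\Phi$ by
$$
\f_y(x)=Z^{d(x,y)}\eta\quad\text{if }d(x,y)<m,\qquad\f_y(x)=0\quad\text{otherwise}.
$$
Then $|\f_y|_2\le m\sqrt{3\cdot2^m}\le2^m$. Let $c$ be the chart on $T=B(y,m+2)$ that directs every edge towards $y$. For $x\in T\smallsetminus\{y\}$, let $x^-$ be the neighbor of $x$ that is closer to $y$. Since $Z^m=0$, we have $\f_y(x)=Z\f_y(x^-)$ for all such $x$. Also $R_T(\f_y)=0$. Therefore
\begin{equation}\label{eq:size}
\|\f_y\|^p\le Q(\eta)+1\le m+1 .
\end{equation}
Let $y'$ be a neighbor of $y$ in $G$. Then $\f_{y'}(x)-Z\f_{y'}(x^-)$ equals $\xi$ for $x=y'$, and vanishes for all other $x\in T\smallsetminus\{y\}$. Moreover $R_T(\f_y-\f_{y'})=0$. So by \eqref{eq:xi},
\begin{equation}\label{eq:edge}
\|\f_y-\f_{y'}\|^p\le|\xi|^p+Q(\eta-Z\eta)+2^p\lesssim1+\sum_{j\ge0}|Z^j(\xi-Z\xi)|^p\lesssim1 .
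\end{equation}
On the other hand, suppose that $d(y,y')\ge m$. The chart on $\{y\}$ and \eqref{eq:sandwich} give
\begin{equation}\label{eq:far}
s_2^p\|\f_y-\f_{y'}\|^p\ge Q(\eta)=\sum_{j\ge0}|Z^j\xi|^p\gtrsim m^\nu ,
\end{equation}
because $|Z^j\xi|\ge1-j|\xi-Z\xi|$.

Insert the vectors $\f_y$ into \eqref{eq:gamma} with the matrix $A_n$ of Lemma~\ref{lem:graph}. Since $2^m=o(n)$, \eqref{eq:far} applies to all but $o(n^2)$ pairs. By \eqref{eq:edge} the edges of $G$ have length $O(1)$. By \eqref{eq:size} the deleted edges contribute $O(m/\sqrt n)$ to the average over edges. Hence
\[
\gamma(A_n,\|\cdot\|_{X_n}^2)\gtrsim m^{2\nu/p}=(\log n)^{2\omega/\pi-o(1)}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

Let $X$ be the $\ell_2$ sum of the spaces $X_n$ of Proposition~\ref{prop:finite} over all large even $n$. Then $S_2(X)\le S$ and $\gamma(A_n,\|\cdot\|_X^2)\ge(\log n)^{2\omega/\pi-o(1)}$. Once we know that $\omega(X)\le\omega$, Theorem~\ref{thm:angle} supplies both the matching upper bound on $\gamma$ and the equality $\omega(X)=\omega$. So the following lemma completes the proof.

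\begin{lemma}
$\omega(X)\le\omega$.
\end{lemma}

\begin{proof}
Let $0<\sigma<\omega(X)$. Lemma~\ref{lem:resolvent}(b) provides a unimodular $\zeta$ with $\sigma\le|\arg\zeta|<\pi/2$, generators $L_j$, and $X_\C$-valued unit vectors $f_j$ with $\|(L_j-\zeta)f_j\|\to0$. We must show that $|\arg\zeta|\le\omega$.

Fix $t>0$ and put $\mu=e^{-t\zeta}$, so that $|\mu|<1$. Let $h$ be a large integer, put $\e=h^{-3}$, and take an integer $d\ge(2S/\e)^2$. Let $\mathcal T$ be the rooted $d$-ary tree with $h$ levels.

Write $X=X'\oplus X''$, where $X''$ is the sum of those $X_n$ with $\log n\ge2|\mathcal T|$. Applying Proposition~\ref{prop:finite}(ii) in each summand shows that every subspace of $X''$ of dimension at most $2|\mathcal T|$ is $S$-isomorphic to a Hilbert space. The space $X'$ is finite-dimensional, and Hilbert-valued functions satisfy $\|(L_j-\zeta)f\|\ge|\Im\zeta|\,\|f\|$. So the $X'_\C$ component of $f_j$ tends to $0$. By \eqref{eq:duhamel}, there are therefore a symmetric stochastic matrix $P$ and an $X''_\C$-valued unit vector $f$ with $\|Pf-\mu f\|\le\e$.

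Label the root of $\mathcal T$ by a uniformly random state. Label the children of each vertex by independent steps of $P$ from the label of that vertex. Let $U_v$ be the value of $f$ at the label of $v$, and define
$$
\mathcal N(a)=\E\Big\|\sum_{v\in\mathcal T}a_vU_v\Big\|^2,\qquad a\in\C^{\mathcal T}.
$$
For each outcome, the real and imaginary parts of the $U_v$ span a space that is $S$-isomorphic to a Hilbert space. Complexify the corresponding inner products, take the expectation, and average over the automorphisms of the rooted tree, which preserve $\mathcal N$. This gives an automorphism-invariant Hermitian form $\mathcal H$ on $\C^{\mathcal T}$, linear in its first variable, with
\begin{equation}\label{eq:form}
\mathcal N(a)\le\mathcal H(a,a)\le S^2\mathcal N(a).
\end{equation}

Let $(e_v)$ be the standard basis, so that $\mathcal N(e_v)=1$. For a vertex $v$ that is not a leaf, let $\bar e_v$ be the average of $e_w$ over the children $w$ of $v$. Iterating \eqref{eq:smooth} shows that $X_\C$ has Rademacher type $2$ with constant $S$. Symmetrizing conditionally on the label of $v$, we get
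$$
\mathcal N(\bar e_v-\mu e_v)^{1/2}\le\frac{2S}{\sqrt d}+\|Pf-\mu f\|\le2\e .
$$
Fix a branch $v_1,\ldots,v_h$ starting at the root, and put $q_i=\mathcal H(e_{v_i},e_{v_i})\in[1,S^2]$. For $i\le j<h$, invariance and the Cauchy--Schwarz inequality give
$$
\mathcal H(e_{v_{j+1}},e_{v_i})=\mathcal H(\bar e_{v_j},e_{v_i})=\mu\,\mathcal H(e_{v_j},e_{v_i})+O(\e).
$$
Hence $\mathcal H(e_{v_j},e_{v_i})=\mu^{j-i}q_i+O(h\e)$ for $i\le j$. For $a_\pm=\sum_{j=1}^he^{\pm\ii jt}e_{v_j}$, summing geometric series yields
\begin{equation}\label{eq:poisson}
\mathcal H(a_\pm,a_\pm)=\frac{1-|\mu|^2}{|1-\mu e^{\pm\ii t}|^2}\sum_{i=1}^hq_i+O_\mu(1).
\end{equation}

The labels along the branch form a stationary reversible chain, so $\mathcal N(a_+)=\mathcal N(a_-)$. By \eqref{eq:form}, the two quantities in \eqref{eq:poisson} are within a factor $S^2$ of each other. Since $\sum_iq_i\ge h$, letting $h\to\infty$ gives
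$$
|1-e^{-t(\zeta\pm\ii)}|\le S\,|1-e^{-t(\zeta\mp\ii)}| .
$$
Letting $t\to0$ gives $|\zeta\pm\ii|\le S|\zeta\mp\ii|$. As $|\zeta|=1$, this says that
$$
\frac{1+|\Im\zeta|}{1-|\Im\zeta|}\le S^2 .
$$
By \eqref{eq:S omega}, $|\Im\zeta|\le\sin\omega$. Since $\Re\zeta>0$, we conclude that $|\arg\zeta|\le\omega$.
\end{proof}

\begin{thebibliography}{ABLT06}

\bibitem[ABLT06]{ABLT06} S.~Arora, B.~Bollob\'as, L.~Lov\'asz and I.~Tourlakis, \emph{Proving integrality gaps without knowing the linear program}, Theory Comput. 2 (2006), 19--51.

\bibitem[Bal92]{Bal92} K.~Ball, \emph{Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. 2 (1992), 137--172.

\bibitem[BCL94]{BCL94} K.~Ball, E.~Carlen and E.~Lieb, \emph{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994), 463--482.

\bibitem[Bol80]{Bol80} B.~Bollob\'as, \emph{A probabilistic proof of an asymptotic formula for the number of labelled regular graphs}, European J. Combin. 1 (1980), 311--316.

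\bibitem[Fri08]{Fri08} J.~Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008), no.~910.

\bibitem[HL22]{HL22} T.~Hyt\"onen and S.~Lappas, \emph{Quantitative estimates for bounded holomorphic semigroups}, arXiv:2208.14198.

\bibitem[Lew78]{Lew78} D.~R.~Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978), 207--212.

\bibitem[MN14]{MN14} M.~Mendel and A.~Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. IH\'ES 119 (2014), 1--95.

\bibitem[Nao14]{Nao14} A.~Naor, \emph{Comparison of metric spectral gaps}, Anal. Geom. Metr. Spaces 2 (2014), 1--52; arXiv:1308.2851.

\bibitem[Nao17]{Nao17} A.~Naor, \emph{A spectral gap precludes low-dimensional embeddings}, Proc. SoCG 2017, 50:1--50:16; arXiv:1611.08861.

\bibitem[Nao21]{Nao21} A.~Naor, \emph{An average John theorem}, Geom. Topol. 25 (2021), 1631--1717; arXiv:1905.01280.

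\bibitem[NPSS06]{NPSS06} A.~Naor, Y.~Peres, O.~Schramm and S.~Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. 134 (2006), 165--197.

\bibitem[Pis82]{Pis82} G.~Pisier, \emph{Holomorphic semi-groups and the geometry of Banach spaces}, Ann. of Math. 115 (1982), 375--392.

\bibitem[Pol26]{Pol26} A.~R.~Polavarapu, \emph{Linear cotype bounds for nonlinear spectral gaps of scalar expanders}, arXiv:2611.05649.

\bibitem[Pre26]{SR26} \emph{A super-reflexive Banach space whose unit sphere does not uniformly embed into Hilbert space}, preprint, arXiv:2612.22918.

\bibitem[PS86]{PS86} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986), 287--309.

\end{thebibliography}

\end{document}
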